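# Arbitrary endomorphisms and one-sided Bernoulli shifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *one-sided Bernoulli shift* is the shift on a sequence of independent random variables with a common law, which may be finite, countable, continuous or mixed. We prove that an arbitrary measure-preserving endomorphism is conjugate to such a shift if and only if it is tree very weak Bernoulli. Hoffman and Rudolph proved this for uniformly $p$-to-one maps, and Jong for maps modeled on a finite probability vector. We also prove a relative version and a local version of the criterion. These give a complete invariant for irreducible positive recurrent Markov shifts. Finally we exhibit a real-analytic uniformly $p$-to-one map of a torus which is very weak Bernoulli but not tree very weak Bernoulli. This answers a question of Hoffman and Rudolph.

## 1. Introduction

The very weak Bernoulli (v.w.B.) condition reduces the recognition of a two-sided Bernoulli shift to a problem of matching names [OW]. A conjugacy between noninvertible maps must also respect the trees of inverse images. Hoffman and Rudolph [HR] built this constraint into a condition called *tree very weak Bernoulli*. They worked with *uniformly $p$-to-one* endomorphisms, which have entropy $\log p$ and give each point $p$ equally likely inverse images. Their main theorem [HR, Theorem 5.5] says that such a map is tree v.w.B. exactly when it is conjugate to the *standard example*, the one-sided shift on $p$ equally likely symbols.

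Here we remove the hypotheses from that theorem. By a one-sided Bernoulli shift we mean the shift on $(A^{\mathbb N},\rho^{\mathbb N})$, where $(A,\rho)$ is any standard probability space. We prove (Theorem 4.3):

> *A measure-preserving endomorphism of a Lebesgue space is conjugate to a one-sided Bernoulli shift if and only if it is tree v.w.B.*

Nothing is assumed about entropy, ergodicity, or the number and weights of the inverse images. The result comes from a relative theorem (Theorem 4.2), which also applies to maps whose weights vary from point to point. Every endomorphism has a canonical *tree factor*, and it is a Bernoulli extension of that factor exactly when it is relatively tree v.w.B.

We then weaken the criterion. The tree v.w.B. condition asks that most pairs of points be well matched. Suppose only that, at each accuracy, a set of pairs of positive measure is asymptotically well matched. Theorem 5.2 shows that this characterizes the Bernoulli extensions of isometric extensions. For a weakly mixing uniformly $p$-to-one map, the weaker condition therefore already gives a conjugacy with the standard example.

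Some such condition is needed even for very regular maps. Let $\mathbb T=\mathbb R/\mathbb Z$ and define a map of $\mathbb T^{q+2}$ by
$$T(w,v^0,\dots,v^q)=(pw,\ v^0+\sin 2\pi w,\ v^1+v^0,\ \dots,\ v^q+v^{q-1}).\tag{1.1}$$
At the end of [HR] it is asked whether a smooth uniformly $p$-to-one map can be v.w.B. without being tree v.w.B. Theorem 6.4 shows that (1.1) is such a map for every $p\ge2$ and all large $q$.

Section 2 constructs the tree factor and the Bernoulli models. Section 3 defines tree v.w.B. and compares couplings with tree isomorphisms. Section 4 proves a recoloring lemma and deduces the isomorphism theorems. That lemma takes the place of the Rokhlin lemmas, the finitely determined property and the copying lemma of [HR]. Section 5 treats the local criterion, and Section 6 treats Markov shifts and the map (1.1).

The closest earlier result is that of Jong [J]. He extended the theorem of [HR] to maps whose inverse images have weights given by a fixed finite probability vector, and whose entropy is that of the vector. The introduction of [HR] announces an extension to bounded finite-to-one maps, relative to their weighted trees. We know of no published proof of it, and the idea of working over the trees is theirs.

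Ashley, Marcus and Tuncel [AMT] classified the finite state one-sided Markov shifts. Rubshtein [Ru] classified the countable state shifts in which all points have the same list of weights, and left the general case open. His partitions $\gamma(T)$ and $\beta(T)$ anticipate our tree factor and relative tail. Our invariant covers the general case, but it is measure-theoretic and does not supply a canonical graph as theirs do. For continuous fibers, Theorem 4.3 gives a necessary and sufficient condition in the problem of coding a stationary process causally and invertibly by independent variables, studied by Wiener [W] and Rosenblatt [Ro]. Examples that are v.w.B. but not tree v.w.B., with no smoothness, appear in [HR2].

Several ideas are borrowed. The iterated Kantorovich metric is Vershik's [V], and Corollary 4.4 is a stationary analogue of his theory of standard filtrations (see also [ES]). The use of Baire category follows Burton and Rothstein, as in [HR]. Synchronizing words come from road coloring [AGW]. Extracting an isometric factor from an invariant kernel is a device of Furstenberg and Zimmer [F], [Z]. Lemma 6.3 is a nonintegrability estimate in the spirit of Dolgopyat [D].

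## 2. Uniform factors

In this section we find, inside any endomorphism, a factor over which all inverse images are equally likely.

Throughout, $X$ is a standard Borel space, $T$ is a Borel map preserving a probability $\mu$, and $\iota:X\to[0,1]$ is a fixed Borel injection. All $\sigma$-algebras are completed. Let $P_x$ be the conditional measure on $T^{-1}x$, so that $\mu=\int P_x\,d\mu(x)$, and put $Pg(x)=\int g\,dP_x$. The *weight* of $x$ is
$$m(x)=P_{Tx}(\{x\}).$$

We regard the natural extension as a stationary sequence $(x_i)_{i\in\mathbb Z}$ with $Tx_i=x_{i-1}$. It is a Markov chain with transitions $P_x$. The index increases as we climb the tree of inverse images, and $x_i$ determines all earlier terms.

Every conull set contains a conull Borel set $X_0$ with $P_x(X_0)=1$ for all $x\in X_0$. We pass to such sets without comment. Thus the almost sure identities in use hold along every chain that we consider.

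Let $\pi:(X,T,\mu)\to(Y,S,\nu)$ be a factor map with $\sigma$-algebra $\mathcal Y$, and put $y_i=\pi x_i$. Write $Q_y$ for the conditional measure on $S^{-1}y$, and $\mu_y$ for that on $\pi^{-1}y$. Write $P_{x,y}$ for the law of $x_1$ given $x_0=x$ and $y_1=y$. Set $m_{\mathcal Y}(x)=P_{Tx,\pi x}(\{x\})$.

**Definition 2.1.** The factor is *one-sided* if $\pi_*P_x=Q_{\pi x}$ a.e., or equivalently if $P$ preserves the bounded $\mathcal Y$-measurable functions. It is *uniform* if, in addition, $m_{\mathcal Y}$ is $\mathcal Y$-measurable. We then write $m_{\mathcal Y}=1/(k\circ\pi)$ and call $k:Y\to\{1,2,\dots,\infty\}$ the *degree*.

For a uniform factor, $P_{x,y}$ is equidistributed on $k(y)$ points if $k(y)<\infty$, and is nonatomic if $k(y)=\infty$. The trivial factor of a uniformly $p$-to-one map is uniform with $k=p$.

For a one-sided factor, the law of $(y_j)_{j>i}$ given $x_i$ depends only on $y_i$. This has the following consequence.

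$(*)$ *Given the whole sequence $(y_j)$, the sequence $(x_i)$ is a Markov chain with marginals $\mu_{y_i}$ and transitions $P_{x_{i-1},y_i}$. In particular $T_*\mu_y=\mu_{Sy}$.*

Let $\mathcal A$ be the smallest $\sigma$-algebra that makes $m$ measurable and whose bounded functions are preserved by $P$.

**Lemma 2.2.** *Every endomorphism has a smallest uniform factor. If $T$ is countable-to-one, this factor is $\bigvee_{i\ge0}T^{-i}\mathcal A$.*

*Proof.* Let $\mathcal Y$ be uniform and let $\mathcal G\subset\mathcal Y$ be any factor. Write $g_1$ for the image of $x_1$ in $\mathcal G$. Given $x_0$ and $g_1$, the law of $y_1$ is $Q_{y_0}$ conditioned on $g_1$. Hence
$$m_{\mathcal G}(x_1)=Q_{y_0}(\{y_1\}\mid g_1)/k(y_1),$$
and so $m_{\mathcal G}$ is $\mathcal Y$-measurable.

Now let $\mathcal G$ be the intersection of all uniform factors, of which $X$ itself is one. It is a factor and it is preserved by $P$. We have just seen that $m_{\mathcal G}$ is measurable for every uniform factor. Thus $\mathcal G$ is uniform.

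Taking $\mathcal G$ trivial in the first paragraph shows that every uniform factor contains $\mathcal A$, and hence contains $\mathcal Y'=\bigvee_{i\ge0} T^{-i}\mathcal A$. The factor $\mathcal Y'$ is one-sided, because $\mathcal Y'=\mathcal A\vee T^{-1}\mathcal Y'$ and $P(g\cdot h\circ T)=h\,Pg$. If $T$ is countable-to-one then, in the notation of this factor, $m_{\mathcal Y'}(x_1)=m(x_1)/Q_{y_0}(\{y_1\})$. So $\mathcal Y'$ is uniform. ∎

We call the smallest uniform factor the *tree factor*. Any conjugacy preserves it, together with its degree.

Now fix any uniform factor $Y$. For finite $k$ let $\lambda_k$ be the uniform measure on $\{0,1/k,\dots,(k-1)/k\}$, and let $\lambda_\infty$ be Lebesgue measure on $[0,1]$.

**Definition 2.3.** A *coloring* is a Borel function $\xi:X\to[0,1]$ such that

1. given $x_0$ and $y_1$, the law of $\xi(x_1)$ is $\lambda_{k(y_1)}$;
2. $x_1=F(x_0,y_1,\xi(x_1))$ almost surely, for some Borel $F$.

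Thus $\xi$ is an isomorphism from $P_{x,y}$ onto $\lambda_{k(y)}$. One coloring is $\xi(x)=P_{Tx,\pi x}\{\iota<\iota(x)\}$.

The *Bernoulli extension* $B(Y,k)$ is the space $Y\times[0,1]^{\mathbb N}$ with the measure $\nu(dy)\prod_{i\ge0}\lambda_{k(S^iy)}(da_i)$ and the map
$$(y,a_0,a_1,\dots)\mapsto(Sy,a_1,a_2,\dots).$$
If $\eta$ satisfies condition 1, then by $(*)$
$$\Phi_\eta(x)=(\pi x,\eta(x),\eta(Tx),\dots)$$
is a factor map onto $B(Y,k)$. We say that $\eta$ is *generating* if $\Phi_\eta$ is an isomorphism. In that case condition 2 holds as well. We say that $X$ is *Bernoulli over $Y$* if it has a generating coloring. This is the same as being conjugate to $B(Y,k)$ by a map commuting with the projections to $Y$.

## 3. Tree very weak Bernoulli

We now define the matching conditions. Below, $f$ is a Borel map from $X$ to a complete separable metric space $(R,d)$ with $d\le1$. It *generates* if the functions $f\circ T^i$, $i\ge0$, generate the $\sigma$-algebra of $X$. It *generates over $Y$* if they do so together with $\pi$.

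**Definition 3.1.** A *one-sided coupling* of length $n$ from $(x,x')$ is a process $(x_i,x_i')_{0\le i\le n}$ starting at $(x,x')$ with the following property. Given $(x_{i-1},x'_{i-1})$, the law of $x_i$ is $P_{x_{i-1}}$ and the law of $x'_i$ is $P_{x'_{i-1}}$. Its *cost* is
$$\frac1n\sum_{i=1}^nE\,d(f(x_i),f(x_i')).$$
It is a *tree coupling* if $m(x_i)=m(x_i')$ for $i\ge1$. It is a *coupling over $Y$* if $\pi x_i=\pi x_i'$ for $i\ge0$.

Each pair $(x_i,x_i')$ determines the earlier pairs, so conditioning on it is conditioning on the entire joint past.

**Definition 3.2.** We say that $T$ and $f$ are *tree v.w.B.* if for each $\varepsilon>0$ and all large $n$ there is a set $G$ with $\mu(G)>1-\varepsilon$, from each pair of whose points there is a tree coupling of length $n$ and cost less than $\varepsilon$.

A weight-preserving isomorphism between two trees of inverse images gives a tree coupling. So the conditions of [HR] and [J] imply this one. In the uniformly $p$-to-one case, Lemma 3.3 shows directly that the definitions agree.

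Fix a uniform factor $Y$. Let $X\times_YX$ be the set of pairs with $\pi x=\pi x'$, and give it the measure $\hat\mu=\int\mu_y\times\mu_y\,d\nu$. The *independent coupling* over $Y$ draws $y_i$ from $Q_{y_{i-1}}$, and then draws $x_i$ and $x'_i$ independently from $P_{x_{i-1},y_i}$ and $P_{x'_{i-1},y_i}$. By $(*)$ it is stationary when started from $\hat\mu$.

For $(x,x')\in X\times_YX$, let $t_n(x,x')$ be the infimum of the costs of couplings over $Y$ of length $n$. Set
$$\bar t_n(f)=\int t_n\,d\hat\mu.$$
We say that $X$ is *tree v.w.B. over $Y$* if $\bar t_n(f)\to0$ for every $f$.

A *matching* of length $n$ is a list of Borel maps $\theta_1,\dots,\theta_n$ such that $\theta_l(x,x',\cdot)$ is an isomorphism from $P_{x,y}$ onto $P_{x',y}$, whenever $\pi x=\pi x'$ and for $Q_{\pi x}$-a.e. $y$. Running the chain $x_l$ and setting $x'_l=\theta_l(x_{l-1},x'_{l-1},x_l)$ gives a coupling over $Y$.

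**Lemma 3.3.** *There are Borel pseudometrics $V_n$ on $X$ with $t_n=V_n/n$ on $X\times_YX$. For each $n$ and $\varepsilon>0$ there is a matching whose cost from every pair in $X\times_YX$ is at most $t_n+\varepsilon$.*

*Proof.* Choose a Borel map $(y,u)\mapsto y^u$ such that $y^u$ has law $Q_y$ when $u$ is uniform in $[0,1]$. We define bounded Polish metric spaces $N_n$ and Borel *tree names* $h_n:X\to N_n$.

Let $N_0$ be a point. Give $R\times N_{n-1}$ the sum metric, and give its probability measures the Kantorovich metric. Let $N_n$ be the space of measurable maps from $[0,1]$ to these measures, with the $L^1$ metric. Let $h_n(x)(u)$ be the law of $(f,h_{n-1})$ under $P_{x,(\pi x)^u}$. Finally let $V_n(x,x')$ be the distance from $h_n(x)$ to $h_n(x')$.

Put $d_n(z,z')=d(f(z),f(z'))+V_{n-1}(z,z')$. Let $W_n(\alpha,\beta)$ be the infimum of the integral of $d_n$ over couplings of $\alpha$ and $\beta$. When $\pi x=\pi x'$, the definitions give
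$$V_n(x,x')=\int W_n(P_{x,y},P_{x',y})\,dQ_{\pi x}(y).\tag{3.1}$$
The first step of a coupling over $Y$, conditioned on $y_1$, couples $P_{x,y_1}$ and $P_{x',y_1}$. So induction on $n$ gives $nt_n\ge V_n$.

For the remaining assertions it suffices to find, for each $j$, a Borel family of isomorphisms $\theta:P_{x,y}\to P_{x',y}$ with
$$\int d_j(z,\theta z)\,dP_{x,y}(z)\le W_j(P_{x,y},P_{x',y})+\varepsilon.$$
Indeed, using these for $j=n,n-1,\dots,1$ gives, by (3.1), a matching of cost at most $V_n/n+\varepsilon$.

If $k(y)<\infty$, Birkhoff's theorem on doubly stochastic matrices shows that some bijection is optimal. Order the atoms by $\iota$ and take the first optimal bijection.

Suppose $k(y)=\infty$. As $d_j$ is separable, we can partition $X$ into countably many Borel sets $C_a$ of $d_j$-diameter at most $\varepsilon/4$. Pick $z_a\in C_a$. Let $(\gamma_{ab})$ be an optimal coupling of the vectors $(P_{x,y}(C_a))_a$ and $(P_{x',y}(C_b))_b$ for the cost $d_j(z_a,z_b)$. Optimal plans for a bounded continuous cost on Polish spaces can be chosen measurably in the marginals [Vi, Corollary 5.22], and we so choose $\gamma$. Its cost is at most $W_j+\varepsilon/2$.

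Using the order given by $\iota$, cut each $C_a$ into consecutive pieces of $P_{x,y}$-measure $\gamma_{ab}$. Likewise cut each $C_b$ into pieces of $P_{x',y}$-measure $\gamma_{ab}$. This is possible because both measures are nonatomic. Map corresponding pieces onto each other by the increasing measure-preserving map. The resulting isomorphism depends measurably on the data and has cost at most $W_j+\varepsilon$. ∎

The next lemma shows that one generating function is enough.

**Lemma 3.4.** *Suppose $f$ generates over $Y$, and let $g$ be any Borel map into a separable metric space of diameter at most $1$. For each $\varepsilon>0$ there is an $L$ such that, for all $n$,*
$$\bar t_n(g)\le\varepsilon+L(\bar t_n(f)+1/n).$$

*Proof.* Approximate $g$ in mean by a function with finitely many values. Approximate the indicator of each of its level sets in $L^1$ by a finite sum of products $\psi(\pi x)\,u(f(x),\dots,f(T^sx))$, with $\psi$ bounded and $u$ bounded and Lipschitz. We obtain $s$, $L'$ and a function $e\ge0$ with $\int e\,d\mu<\varepsilon/2$ such that, on $X\times_YX$,
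$$d(g(x),g(x'))\le e(x)+e(x')+L'\sum_{j=0}^sd(f(T^jx),f(T^jx')).$$
Average this along a nearly optimal matching for $f$, started from $\hat\mu$. Each $x_i$ and $x_i'$ has law $\mu$, and at most $(s+1)^2$ terms involve indices $i-j\le0$. The result follows with $L=L'(s+1)^2$. ∎

## 4. The recoloring lemma

This section contains the isomorphism theorems. The plan is to recolor long stretches of the tree so that their colors describe paths in a fixed reference tree. The difficulty is that the new colors must also reveal where each stretch begins. We arrange this with a clock that ignores the colors while they are being changed.

**Lemma 4.1 (recoloring lemma).** *Suppose that for a.e. $y$ we have $k(S^iy)\ge2$ for infinitely many $i$. Let $\xi$ be a coloring and $g:X\to[0,1]$ a Borel function. Give $f=(\xi,g)$ the maximum metric, and suppose $\inf_n\bar t_n(f)=0$. Then for each $\varepsilon>0$ there are a coloring $\eta$ and a bounded Borel function $h$ on $B(Y,k)$ with*
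$$\int|\eta-\xi|\,d\mu\le\varepsilon,\qquad\int|g-h\circ\Phi_\eta|\,d\mu\le\varepsilon.$$

*Proof.* Put $\delta=\varepsilon/5$ and choose $N$ with $\bar t_N(f)<\delta$. Write $\mu_y$ as the law of $\sigma_u(y)$, where $u$ is uniform in $[0,1]$ and $\sigma_u(y)$ is jointly Borel. By Fubini's theorem some $\sigma=\sigma_u$ satisfies $\pi\sigma(y)=y$ a.e., takes values a.e. in our conull set, and has
$$\int t_N(x,\sigma(\pi x))\,d\mu<\delta.$$
By Lemma 3.3 there is a matching $\theta_1,\dots,\theta_N$ whose cost $C(x)$ from $(x,\sigma(\pi x))$ satisfies $\int C\,d\mu<2\delta$.

*The clock.* Write $\xi_i=\xi(x_i)$, and call $i$ a *signal* if $\xi_i\ge1/2$. Given $(y_j)$, the signals are independent. Each has probability at most $1/2$, and at least $1/3$ when $k(y_i)\ge2$. For a large integer $M$, consider the following recursion in $\{0,\dots,M\}$:
$$c_i=\begin{cases}c_{i-1}-1&\text{if }c_{i-1}>0,\\ M&\text{if }c_{i-1}=0\text{ and }\xi_i\ge1/2,\\ 0&\text{if }c_{i-1}=0\text{ and }\xi_i<1/2.\end{cases}\tag{4.1}$$
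Any $M$ consecutive steps without a signal bring every state to $0$. Almost surely such runs occur arbitrarily far in the past. So (4.1) has exactly one solution indexed by $\mathbb Z$. It is stationary, and $c_i$ is a function of $(\xi_j)_{j\le i}$ and hence of $x_i$. The same statements hold for any other coloring in place of $\xi$.

The values $1,\dots,M$ of $c_0$ are equally likely, so each has probability at most $1/M$. Let $K\le M$, and suppose that $c_0=0$ and that there is a signal $i\in(-K,0]$. Then $c_{i-1}>0$, since otherwise $c_0=M+i>0$. So the clock takes the value $1$ at some time in $[-K,-1]$. Therefore
$$\Pr(c_0=0)\le\Pr(\text{no signal in }(-K,0])+K/M.$$
By the hypothesis on $k$, the first term tends to $0$ as $K\to\infty$. Fix $M$ so large that $\Pr(c_0=0)<\delta$ and $N/M<\delta$.

*The blocks.* For a residue $j$ modulo $N$, call $i$ a *start* if $c_i\ge N$ and $c_i\equiv j$. The events "$0$ is a start" are disjoint for the $N$ choices of $j$. So we can fix $j$ with
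$$E[C(x_0);\ 0\text{ is a start}]<2\delta/N.\tag{4.2}$$
The *block* of a start $i$ is $\{i+1,\dots,i+N\}$. Distinct blocks are disjoint. If $i$ lies in a block then $c_{i-1}>0$. If $N\le c_{i-1}\le M-N+1$ then $i$ lies in a block. Hence
$$\Pr(0\text{ lies in no block})\le\Pr(c_0=0)+2N/M<3\delta.\tag{4.3}$$

*The new colors.* For a start $i$, put $x'_0=\sigma(y_i)$, and for $1\le l\le N$ put
$$x'_l=\theta_l(x_{i+l-1},x'_{l-1},x_{i+l}),\qquad\eta_{i+l}=\xi(x'_l).$$
At times $i$ outside the blocks put $\eta_i=\xi_i$. This rule is stationary and uses only the past, so $\eta_i=\eta(x_i)$ for a Borel function $\eta$.

The point $x_{i-1}$ determines whether $i$ lies in a block. If it does, $x_{i-1}$ also determines its position $l$ and the point $x'_{l-1}$. So on the fiber carrying $P_{x_{i-1},y_i}$, the function $\eta$ is either $\xi$, or an isomorphism onto $P_{x'_{l-1},y_i}$ followed by $\xi$. Thus $\eta$ is a coloring.

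*Decoding.* We have $\eta_i=\xi_i$ whenever $c_{i-1}=0$, and these are the only times at which (4.1) reads a color. So $(c_i)$ also solves the recursion driven by $\eta$. By uniqueness, $c_i$ is a function of $(\eta_j)_{j\le i}$.

Therefore $\Phi_\eta(x_0)$ determines whether $0$ lies in a block, and if so its start $i$ and position $l=-i$. It then determines $x'_l$, through
$$x'_0=\sigma(y_i),\qquad x'_s=F(x'_{s-1},y_{i+s},\eta_{i+s}),$$
where $F$ inverts $\xi$ as in Definition 2.3. Define $h$ to be $g(x'_l)$ in this case, and $0$ otherwise.

Within a block, both $|\eta-\xi|$ and $|g-h\circ\Phi_\eta|$ are bounded by the distance between the values of $f$ at the matched points. The event that $0$ is a start is determined by $x_0$. By stationarity and the Markov property, each of the two integrals is therefore at most
$$\Pr(0\text{ lies in no block})+N\,E[C(x_0);\ 0\text{ is a start}].$$
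By (4.2) and (4.3) this is less than $5\delta$. ∎

**Theorem 4.2.** *Let $Y$ be a uniform factor of an endomorphism $(X,T,\mu)$. The following are equivalent.*

(a) *$X$ is Bernoulli over $Y$.*

(b) *$X$ is tree v.w.B. over $Y$.*

(c) *$\liminf_n\bar t_n(f)=0$ for some $f$ that generates over $Y$.*

(d) *Every coloring is an $L^1$ limit of generating colorings.*

*Proof.* If $\xi$ is a generating coloring, the matching that preserves colors gives $\bar t_n(\xi)=0$. So (a) implies (b) by Lemma 3.4. Taking $f=\iota$ shows that (b) implies (c). Colorings exist, so (d) implies (a).

Assume (c). By Lemma 3.4, $\liminf_n\bar t_n(f)=0$ for every $f$. The set of $y$ with $k(S^iy)\ge2$ for infinitely many $i$ is invariant. By Poincaré recurrence, $k=1$ a.e. off this set. We may treat the two invariant pieces separately.

If $k=1$, the independent coupling is the only coupling over $Y$. As it is stationary,
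$$\bar t_n(\iota)=\int|\iota(x)-\iota(x')|\,d\hat\mu\quad\text{for all }n.$$
This integral must vanish. So $\pi$ is an isomorphism, and the only coloring is generating.

On the other piece Lemma 4.1 applies. Let $\mathcal C$ be the closure of the set of colorings in $L^1(\mu)$. Condition 1 of Definition 2.3 is closed, so $\Phi_\eta$ is a factor map onto $B(Y,k)$ for every $\eta\in\mathcal C$.

For each $h\in L^1(B(Y,k))$, the map $\eta\mapsto h\circ\Phi_\eta$ is continuous from $\mathcal C$ to $L^1(\mu)$. This is clear when $h$ is a bounded function of $y$ times a Lipschitz function of finitely many $a_i$. Such products span a dense subspace, and every $\Phi_\eta$ preserves measure, so it holds for all $h$. Consequently the sets
$$U_j=\Big\{\eta\in\mathcal C:\ \int|\iota-h\circ\Phi_\eta|\,d\mu<1/j\text{ for some }h\Big\}$$
are open. They are dense by Lemma 4.1 with $g=\iota$. By Baire's theorem $\bigcap_jU_j$ is dense in $\mathcal C$. For $\eta$ in this intersection, $\iota$ is measurable with respect to $\Phi_\eta$. So $\eta$ is a generating coloring, and (d) holds. ∎

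**Theorem 4.3.** *For any endomorphism $(X,T,\mu)$ the following are equivalent.*

(a) *$T$ is conjugate to a one-sided Bernoulli shift.*

(b) *$T$ and $f$ are tree v.w.B. for every $f$.*

(c) *$T$ and $f$ are tree v.w.B. for some generating $f$.*

*Proof.* Assume (a). Given $f$, choose $f'$ depending on $s$ coordinates with $\int d(f,f')\,d\mu<\varepsilon^2$. Put $e_n=\frac1n\sum_{i=1}^nP^i\,d(f,f')$. The set $G=\{e_n<\varepsilon\}$ has measure greater than $1-\varepsilon$. Adjoining the same new symbols to $x$ and $x'$ is a tree coupling. Its cost is at most $e_n(x)+e_n(x')+s/n$. This gives (b), and (b) implies (c).

Assume (c). If there is a tree coupling from $(x,x')$, then $m$ has the same law under $P_x$ and $P_{x'}$. So this law is a.e. equal to a fixed measure $\omega$. Hence $m(x_i)$ is independent of $x_{i-1}$, and the functions $m\circ T^i$ generate a one-sided factor $Y$ on which they are i.i.d.

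Given $x_0$ and $m(x_1)=s>0$, the point $x_1$ is equidistributed on $\omega(\{s\})/s$ atoms. Given $x_0$ and $m(x_1)=0$, its law is nonatomic. So $Y$ is uniform, and its degree is a function of $m$.

A tree coupling from a pair in $X\times_YX$ is a coupling over $Y$. With $G$ as in Definition 3.2 we have $\hat\mu(G\times G)>1-2\varepsilon$, so $\bar t_n(f)\le3\varepsilon$ for large $n$. By Theorem 4.2 there is a generating coloring $\eta$. The pairs $(m,\eta)\circ T^i$ are i.i.d. and generate $X$, which proves (a). ∎

It is natural to ask what happens if the couplings need not preserve weights. Call $T$ and $f$ *one-sidedly v.w.B.* if Definition 3.2 holds with one-sided couplings in place of tree couplings. Let $B_\infty$ be the one-sided Bernoulli shift with base $([0,1],\lambda_\infty)$.

**Corollary 4.4.** *The following are equivalent.*

(a) *$T$ and some generating $f$ are one-sidedly v.w.B.*

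(b) *$T\times B_\infty$ is conjugate to $B_\infty$.*

(c) *$T$ is a one-sided factor of a one-sided Bernoulli shift.*

*If $m$ is constant, these hold exactly when $T$ is itself a one-sided Bernoulli shift.*

*Proof.* Assume (a). In $T\times B_\infty$ all weights vanish, so every one-sided coupling is a tree coupling. Extend a coupling for $T$ by giving both points the same independent new symbols in $B_\infty$. This shows that the product and the generating function $(f,a_0)$ are tree v.w.B. By Theorem 4.3 the product is a Bernoulli shift. Its base is nonatomic, so (b) holds.

The projection from $T\times B_\infty$ to $T$ is one-sided, so (b) implies (c). A one-sided factor map $\phi$ carries one-sided couplings to one-sided couplings. So (c) implies (a), by Theorem 4.3(b) applied to $\iota\circ\phi$. If $m$ is constant, (a) is the same as Theorem 4.3(c). ∎

## 5. A local criterion

Next we show how much survives when only a small set of pairs can be matched. In this section $X$ is ergodic and $Y$ is a uniform factor of degree $k$. Given $f$, put
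$$t=\limsup_nV_n/n.$$
This is a Borel pseudometric on $X$, equal to $\limsup_n t_n$ on $X\times_YX$.

**Definition 5.1.** We say that $X$ is *locally tree v.w.B. over $Y$* if, for some $f$ generating over $Y$, we have $\hat\mu\{t<\varepsilon\}>0$ for every $\varepsilon>0$.

A factor $Z$ with $\mathcal Y\subset\mathcal Z$ is *isometric over $Y$* if the following two conditions hold.

1. $\mathcal Z=\mathcal Y\vee T^{-1}\mathcal Z$.
2. $\mathcal Z$ is generated by $\mathcal Y$ and a map $\zeta$ into a separable metric space, such that $d(\zeta(x),\zeta(x'))$ is $T\times T$-invariant $\hat\mu$-a.e.

Condition 1 says that $z_1$ is determined by $z_0$ and $y_1$. It follows that $Z$ is a uniform factor with the same degree $k$. It also follows that a coupling over $Y$ from a pair in $X\times_ZX$ is a coupling over $Z$.

Write $\mathcal X$ for the $\sigma$-algebra of $X$. The *relative tail* over $Y$ is $\bigcap_n(\mathcal Y\vee T^{-n}\mathcal X)$.

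**Theorem 5.2.** *An ergodic endomorphism $X$ is locally tree v.w.B. over $Y$ if and only if it is Bernoulli over some factor $Z$ that is isometric over $Y$. In that case $Z$ is the relative tail.*

*Proof.* Suppose that $f$ is as in Definition 5.1. Under the independent coupling, (3.1) gives
$$V_n(x_0,x_0')\le1+E[V_{n-1}(x_1,x_1')\mid x_0,x_0'].$$
Divide by $n$ and apply Fatou's lemma. We find that $t(x_i,x_i')$ is a bounded submartingale. Started from $\hat\mu$ it is stationary. So it is a martingale with constant second moment, and is therefore constant in $i$. Thus for a.e. $x$,
$$t(x,x')=t(Tx,Tx')\quad\text{for }\mu_{\pi x}\text{-a.e. }x'.\tag{5.1}$$
Put $b_\varepsilon(x)=\mu_{\pi x}\{x':t(x,x')<\varepsilon\}$. By (5.1) and $T_*\mu_y=\mu_{Sy}$, this function is invariant. Hence it is a constant, and the constant is positive by hypothesis.

With $\sigma_u$ as in the proof of Lemma 4.1, define $\zeta(x)\in L^1[0,1]$ by $\zeta(x)(u)=t(x,\sigma_u(\pi x))$. For $x,x'$ in a conull set with $\pi x=\pi x'=y$, (5.1) gives
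$$\|\zeta(x)-\zeta(x')\|_1=\int|t(x,x'')-t(x',x'')|\,d\mu_y(x'')=\|\zeta(Tx)-\zeta(Tx')\|_1.$$
So $(\pi,\zeta)$ and $(\pi,\zeta\circ T)$ have the same level sets there. They therefore generate the same $\sigma$-algebra $\mathcal Z$. This is a factor, and it is isometric over $Y$.

Suppose that $x,x'$ lie in a conull set and have the same image in $Z$. For each rational $\varepsilon>0$, since $b_\varepsilon>0$, there is an $x''$ with $t(x',x'')=t(x,x'')<\varepsilon$. Hence $t(x,x')=0$. By bounded convergence, the quantities $\bar t_n(f)$ formed over $Z$ tend to $0$. Theorem 4.2 shows that $X$ is Bernoulli over $Z$.

Conversely, let $Z$ be isometric over $Y$ and let $\xi$ be a generating coloring over $Z$. It is also a coloring over $Y$. Take $f=(\zeta,\xi)$, with the maximum metric truncated at $1$, and use the matching over $Y$ that preserves colors. The sequences $z_i$ and $z'_i$ are determined by their initial values and $(y_i)$. So they evolve as under the independent coupling, and $d(\zeta(x_i),\zeta(x_i'))$ is constant. Thus $t(x,x')\le d(\zeta(x),\zeta(x'))$ for $\hat\mu$-a.e. pair. By separability, the right side is less than $\varepsilon$ on a set of positive measure.

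Finally, by condition 1, $\mathcal Y\vee T^{-n}\mathcal X$ is generated by $\mathcal Z$ and the functions $\xi\circ T^i$, $i\ge n$. These functions are independent given $\mathcal Z$. The conditional zero-one law identifies the relative tail with $\mathcal Z$. ∎

**Corollary 5.3.** (a) *An ergodic $X$ is Bernoulli over $Y$ if and only if it is locally tree v.w.B. over $Y$ and $T\times T$ is ergodic for $\hat\mu$.*

(b) *Let $X$ and $X'$ be ergodic and locally tree v.w.B. over their tree factors. They are conjugate if and only if there is a conjugacy between their relative tails carrying $k$ to $k'$.*

*Proof.* (a) If $\hat\mu$ is ergodic, (5.1) makes $t$ constant. The constant is $0$, and Theorem 4.2 applies. Conversely, suppose that $X$ is Bernoulli over $Y$. It is locally tree v.w.B. by Theorem 5.2. The fiber product is generated by $Y$ and conditionally independent pairs of colors. By the zero-one law its invariant functions are $\mathcal Y$-measurable, and hence constant.

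(b) Any conjugacy preserves the tree factor, the degree and the relative tail. Conversely, Theorem 5.2 identifies $X$ with $B(Z,k)$ and $X'$ with $B(Z',k')$. ∎

## 6. Examples

We begin with Markov shifts. Let $(s_i)$ be a stationary Markov chain with kernel $K$. Put $x_i=(s_i,s_{i-1},\dots)$, and let $T$ delete the first coordinate. Then $P_x$ adjoins a new state drawn from $K(s_0,\cdot)$. Every one-sided Markov shift has this form, with $K$ the reversed kernel. We take $f(x)=s_0$.

**Corollary 6.1.** *The shift of an irreducible positive recurrent chain on a countable set is Bernoulli over a finite extension $Z$ of its tree factor. The pair $(Z,k)$ is a complete conjugacy invariant for these shifts.*

*Proof.* The weight $m(x)=K(s_{-1},s_0)$ is a function of $(s_0,s_{-1})$, and $P$ preserves the class of such functions. By Lemma 2.2, the point $y_1$ of the tree factor is therefore determined by $y_0$, $s_0$ and $s_1$.

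Take two points with the same $y_0$ and $s_0$. Adjoining the same new states to both is a coupling over $Y$ of cost $0$. Such pairs have positive $\hat\mu$-measure, because there are only countably many states. So Theorem 5.2 applies, and in its proof $b=\lim_{\varepsilon\to0}b_\varepsilon$ is positive. Almost every fiber of $Z$ over $Y$ then consists of $1/b$ points. The last assertion is Corollary 5.3(b). ∎

**Corollary 6.2.** *Suppose the state space is standard Borel, and all the measures $K(s,\cdot)$ are absolutely continuous with respect to one nonatomic $\sigma$-finite measure. If the shift is weakly mixing, it is conjugate to $B_\infty$.*

*Proof.* The trivial factor is uniform with $k=\infty$. The densities lie in a separable $L^1$ space. So for each $\varepsilon$, a set of pairs of positive measure has $K(s_0,\cdot)$ and $K(s_0',\cdot)$ within $\varepsilon$ in total variation. For such a pair, couple the first step maximally and keep the chains together once they agree. This gives $t\le\varepsilon$. Now apply Corollary 5.3(a). ∎

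We turn to the map (1.1). Write $\varphi(w)=\sin2\pi w$, and let $\|\cdot\|$ denote the distance to the nearest integer. Fix $p\ge2$ and put
$$\kappa=\frac1{7p^7\log p}.$$
Let $(w_i)_{i\ge0}$ be the chain of inverse images of $w\mapsto pw$. For $\frac1{2p}\le|\Delta|\le\frac12$ set
$$D=\sum_{i\ge1}\big(\varphi(w_i+\Delta p^{-i})-\varphi(w_i)\big).$$

**Lemma 6.3.** *There is a constant $C$, depending only on $p$, such that $\Pr(\|D-a\|\le s)\le Cs^\kappa$ for all $w_0$, $\Delta$, $a$ and $s>0$.*

*Proof.* The $i$th term of $D$ is
$$\beta_i=A_i\cos(2\pi w_i+\pi\Delta p^{-i}),\qquad A_i=2\sin(\pi\Delta p^{-i}),$$
and $2p^{-i-1}\le|A_i|\le\pi p^{-i}$. In particular
$$\sum_{i>n}|\beta_i|\le\pi p^{-n}.\tag{6.1}$$
Write $\mathbf e(w)=e^{2\pi\sqrt{-1}\,w}$. The mean of $\mathbf e(w_i)$ given $w_{i-1}$ vanishes, so the $\beta_i$ are martingale differences. The mean of $\mathbf e(2w_{n+2})$ given $w_n$ also vanishes. Hence
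$$\operatorname{Var}(D\mid w_n)\ge E[\beta_{n+2}^2\mid w_n]=A_{n+2}^2/2\ge2p^{-2n-6}.$$
So any path $w_0,\dots,w_n$ has two infinite continuations whose values of $D$ differ by more than $2p^{-n-3}$.

By (6.1), changing a path after time $n+7$ alters $D$ by at most $2\pi p^{-n-7}$. Also $2p^{-n-3}-4\pi p^{-n-7}>p^{-n-3}$. Thus, for any interval $J$ of length at most $p^{-n-3}$, one of the $p^7$ continuations to time $n+7$ makes $D\in J$ impossible.

If $|J|\le p^{-7j}$, apply this for $n=0,7,\dots,7(j-1)$ to obtain
$$\Pr(D\in J)\le(1-p^{-7})^j\le(p^{-7j})^\kappa.$$
Since $|D|\le\pi$, only boundedly many integer translates of an interval matter, and the lemma follows. ∎

We use the following theorem of Rudolph [R]: *a compact group extension of a two-sided Bernoulli shift, if weakly mixing, is isomorphic to a two-sided Bernoulli shift.*

**Theorem 6.4.** *Let $p\ge2$ and $q>7p^7\log p$. With Lebesgue measure, the real-analytic map (1.1) is uniformly $p$-to-one and its natural extension is Bernoulli, so it is v.w.B. It is not tree v.w.B., and it is not conjugate to a one-sided Bernoulli shift.*

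*Proof.* The map is a $p$-fold covering with constant Jacobian $p$. So it preserves Lebesgue measure and has equal weights. It is built from $w\mapsto pw$ by $q+1$ successive circle extensions, so its entropy is $\log p$.

*The natural extension is Bernoulli.* We first prove weak mixing. Let
$$\Psi=\sum_{l\in\mathbb Z^{q+1}}\Psi_l(w)\,\mathbf e(l\cdot v)$$
be an $L^2$ eigenfunction with eigenvalue $\lambda$. Comparing coefficients gives
$$\lambda\Psi_{l'}(w)=\Psi_l(pw)\,\mathbf e(l_0\varphi(w)),\qquad l'=(l_0+l_1,\dots,l_{q-1}+l_q,l_q).$$
So $\|\Psi_l\|_2$ is constant on the orbits of $l\mapsto l'$. These orbits are infinite unless $l_1=\dots=l_q=0$. Hence only $l=(l_0,0,\dots,0)$ can contribute.

Suppose that $\psi=\Psi_l$ is nonzero for such an $l$. Its modulus is constant, by ergodicity of $w\mapsto pw$. Let $w_0$ be uniform, and take $\Delta=1/2$ and $w'_i=w_i+\Delta p^{-i}$. Iterating the equation along both chains gives
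$$\mathbf e\Big(l_0\sum_{i=1}^n\beta_i\Big)=\frac{\psi(w_n')}{\psi(w_n)}\cdot\frac{\psi(w_0)}{\psi(w_0')}.$$
The first quotient tends to $1$ in probability, since $w_n$ is uniform and translation is continuous in $L^1$. So $\mathbf e(l_0D)$ is a function of $w_0$. By Lemma 6.3 the law of $D$ given $w_0$ has no atoms, and so $l_0=0$. Thus $\Psi$ depends only on $w$, and it is constant because $w\mapsto pw$ is mixing.

It follows that the natural extension of $T$ is weakly mixing, as are its factors. It is a tower of $q+1$ circle extensions over the two-sided $p$-shift. Applying Rudolph's theorem at each stage shows that it is Bernoulli.

*The map is not tree v.w.B.* Let $f$ be the identity, with the maximum metric on the torus. Consider any one-sided coupling of length $n$ from a pair with $\|w_0-w_0'\|\ge\frac1{2p}$. These pairs have product measure at least $1/2$. Put
$$e_i=d(x_i,x_i'),\qquad u^j_i=v'^{\,j}_i-v^j_i\in\mathbb T.$$
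Below, $C$ denotes constants depending only on $p$ and $q$.

From (1.1),
$$u^0_i=u^0_{i-1}-(\varphi(w_i')-\varphi(w_i)),\qquad u^j_{i-1}-u^j_i=u^{j-1}_i\quad(j\ge1).$$
The second relation gives $u^j_i-u^j_{i+h}=\sum_{a=1}^hu^{j-1}_{i+a}$. Iterating it $q$ times,
$$\sum_{l=0}^q(-1)^l\binom ql u^q_{i+lh}=\sum_{a_1,\dots,a_q=1}^hu^0_{i+a_1+\dots+a_q}.\tag{6.2}$$

Call $\tau$ a *break* if $\|w_\tau-w_\tau'\|\ge\frac1{2p}$. Time $0$ is a break, and $e_\tau\ge\frac1{2p}$ at every break. At a break write $w'_\tau=w_\tau+\Delta$ with $|\Delta|\le1/2$. Until the next break we must have
$$w'_{\tau+i}=w_{\tau+i}+\Delta p^{-i},$$
because every other inverse image is at distance at least $\frac1{2p}$ from $w_{\tau+i}$.

Continue the chain $(w_i)$ beyond time $n$. Form the sum $D$ from $\Delta$ and $(w_{\tau+i})_{i\ge0}$, and put $\delta_\tau=u^0_\tau-D\in\mathbb T$. By (6.1), until the next break,
$$\|u^0_{\tau+i}-\delta_\tau\|\le\pi p^{-i}.\tag{6.3}$$
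Since the coupling is one-sided, $(w_{\tau+i})$ is still the chain of inverse images after conditioning on $(x_\tau,x'_\tau)$. As $1/q<\kappa$, Lemma 6.3 gives, on the event that $\tau$ is a break,
$$E\big[\|\delta_\tau\|^{-1/q}\bigm| x_\tau,x_\tau'\big]\le C.\tag{6.4}$$

We claim that if $\tau$ is the only break in $[\tau,\tau+\ell)\subset[0,n]$, then
$$\ell\le C\|\delta_\tau\|^{-1/q}+C\sum_{i=0}^{\ell-1}e_{\tau+i}.\tag{6.5}$$
Let $h\ge1$ be the largest integer with $h^q\|\delta_\tau\|\le1/2$. Then $h\le\|\delta_\tau\|^{-1/q}$, and
$$\|h^q\delta_\tau\|=h^q\|\delta_\tau\|>2^{-q-1}.$$
Choose an integer $C_1$, depending only on $q$, so that $\pi h^q2^{-i}\le2^{-q-2}$ whenever $i\ge C_1h$. For $C_1h\le i<\ell-qh$, (6.3) shows that the right side of (6.2), taken at time $\tau+i$, is within $2^{-q-2}$ of $h^q\delta_\tau$. Hence
$$2^{-q-2}\le\sum_{l=0}^q\binom ql e_{\tau+i+lh}.$$
Summing over these $i$ gives $\ell-(C_1+q)h\le2^{2q+2}\sum_{i<\ell}e_{\tau+i}$, which proves (6.5).

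Now cut $\{0,\dots,n\}$ at the breaks, add the inequalities (6.5), and take expectations using (6.4). The number of breaks is at most $2p\sum_ie_i$, so
$$n+1\le C\,E(\text{number of breaks})+C\,E\sum_{i=0}^ne_i\le C\,E\sum_{i=0}^ne_i.$$
Thus for large $n$ the cost of every one-sided coupling is bounded below by a positive constant, on a fixed set of pairs of measure at least $1/2$. So $T$ and $f$ are not tree v.w.B. By Theorem 4.3, $T$ is not conjugate to a one-sided Bernoulli shift. ∎

Hoffman and Rudolph proved that a weakly mixing isometric extension of the standard example is conjugate to it, provided the cocycle is summable [HR, Theorem 6.4]. Our example shows that this proviso cannot be dropped. So Rudolph's theorem has no one-sided counterpart.

**Corollary 6.5.** *For each $p\ge2$, the standard example has a weakly mixing circle extension that is not conjugate to it.*

*Proof.* The tower leading from $w\mapsto pw$ to (1.1) begins with the standard example and ends with a map not conjugate to it. Every stage is weakly mixing. Take the first stage that is not conjugate to the standard example. ∎

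The bound on $q$ has not been optimized. We do not know the least dimension in which a smooth example exists.
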